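# The Ein–Erman–Lazarsfeld normal distribution conjecture holds only for curves

Claude

*Autonomous unpublished manuscript*

**Abstract.** Ein, Erman and Lazarsfeld conjectured that each of the rows $1,\dots,n$ of the Betti table of a smooth projective $n$-fold becomes Gaussian as the embedding becomes more positive. We show that this fails for every variety of dimension $n\ge2$. For surfaces we find the leading term of the Betti numbers. For $n\ge3$ we show that the linear strand is exponentially smaller than a Koszul complex, and we find the order of the exponent. We also prove that the middle row of a threefold is Gaussian.

## 1. Introduction

Let $X$ be a smooth projective variety of dimension $n$ over an algebraically closed field $\Bbbk$ of any characteristic. Fix an ample divisor $A$ and any divisor $P$. For $d\gg0$ put
$$L=dA+P,\qquad r=h^0(L)-1\asymp d^n .$$
Let $k_{p,q}=\dim K_{p,q}(X;L)$ be the number of minimal $p$-th syzygies of degree $p+q$ of $\bigoplus_m H^0(mL)$ over $\operatorname{Sym}H^0(L)$. Ein and Lazarsfeld asked for the asymptotics of these numbers [EL1, Problem 7.3]. The following answer was proposed in [EEL, Conjecture B]; see also [EL2, Conjecture 3.2].

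**Conjecture (Ein–Erman–Lazarsfeld).** For each $1\le q\le n$ there is a function $F_q(d)$ such that $F_q(d)\,k_{p_d,q}\to e^{-a^2/2}$ whenever $(2p_d-r)/\sqrt r\to a$.

### Previous results

The conjecture holds for curves [EEL, Proposition A]. For general curves of large degree the whole Betti table is now known [LLP].

In higher dimension, Ein–Lazarsfeld [EL1] and Park [P] determined asymptotically which $k_{p,q}$ are nonzero. In particular, almost every entry in rows $1,\dots,n$ is nonzero. The best general estimates of size that we know are Erman's [E]. They bound $\sum_qk_{p,q}$ by binomial coefficients up to powers of $r$, with factors $r^{\pm n}$ for $\mathbb P^n$, and they do not separate the rows. Bruce [B] found non-Gaussian behaviour when $L$ grows in a semiample direction, a setting outside the conjecture.

We know of no variety of dimension at least two for which the conjecture had been proved or refuted.

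### New results

Write $x_+=\max(x,0)$. Constants may depend on $X$, $A$ and $P$.

**Theorem A.** Let $n=2$ and fix $\varepsilon>0$. Uniformly for $\varepsilon r\le p\le(1-\varepsilon)r$,
$$k_{p,1}=\binom{r-1}{p}\Big((r-2p)_++O(\sqrt r)\Big),\qquad k_{p-1,2}=\binom{r-1}{p}\Big((2p-r)_++O(\sqrt r)\Big).$$
The conjecture fails for both $q=1$ and $q=2$.

**Theorem B.** Let $n\ge3$. There are $c,C>0$ such that for $d\gg0$
$$2^{\,r-Cd^{n-1}}\le\sum_pk_{p,1}\le2^{\,r-cd^{n-1}} .$$
For fixed $a$ and $d\gg0$ we have $k_{p+1,1}\le(1-c/d)\,k_{p,1}$ whenever $|p-r/2|\le a\sqrt r$. The conjecture fails for $q=1$. It also fails for $q=n$ if $H^{n-1}(\mathcal O_X)=H^n(\mathcal O_X)=0$.

**Theorem C.** Let $n=3$ and fix $a$. Then $k_{p,2}=\frac r4\binom rp\big(1+O(1/d)\big)$ for $|p-r/2|\le a\sqrt r$. Hence the conjectured limit holds for $q=2$.

So the conjecture is true for $X$ if and only if $X$ is a curve. For $\mathbb P^3$, exactly the middle row is Gaussian. We do not treat the remaining rows in higher dimension, nor the exact profile for surfaces when $|p-r/2|=O(\sqrt r)$.

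### Method

Brown and Erman [BE] regard the Koszul differential $\sum x_i\otimes e_i$ as a Fourier–Mukai kernel on "$X\times\operatorname{Spec}E$", where $E$ is an exterior algebra. They obtain exactness statements by restricting this kernel to subsets of the exterior variables.

We use that idea quantitatively, with $E=\Lambda H^0(L)^*$. The cycles of all homological degrees form one $E$-module, and we measure its size against $\dim E$. This density can only increase when the kernel is restricted to fewer exterior variables or is degenerated. The main step, Lemma 2.4, cuts both factors of $X\times\operatorname{Spec}E$ at once.

Several other ideas are borrowed:

- Lemma 2.2 extends the general-points proof of Green's vanishing theorem [G, Theorem 3.a.1].
- Lemma 2.7 uses exterior initial modules, as in [AHH].
- Lemma 4.1 is in the spirit of the Horace method [Hi].
- Section 5 uses regular subdivisions [S] and the polytopes of Stanley and Pitman [SP].
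- Lemma 6.1 adapts Lazarsfeld's regularity argument for branched covers [La].

We often use Hoeffding's inequality: a sum $Y$ of $M$ independent $\{0,1\}$-valued random variables satisfies $\Pr(Y\le\mathbb EY-\theta)\le\exp(-2\theta^2/M)$ for $\theta\ge0$. A *random subset* contains each element independently with probability $1/2$.

## 2. The density of Koszul cycles

A *pairing* is a linear map $\mu:V\otimes U\to T$ with $V$ and $U$ finite dimensional. For $\xi\in V^*$ let $\iota_\xi$ denote contraction on $\Lambda V$. Using dual bases $v_j,\xi_j$, put
$$\partial_\mu=\sum_j\iota_{\xi_j}\otimes\mu(v_j\otimes-):\ \Lambda V\otimes U\to\Lambda V\otimes T,$$
$$Z(\mu)=\ker\partial_\mu,\qquad \delta(\mu)=2^{-\dim V}\dim Z(\mu).$$
The space $Z(\mu)$ is graded by exterior degree and is stable under contractions. Clearly $\delta(\mu)\le\dim U$.

**Lemma 2.1.**

(a) Suppose $V,U,T$ are graded by real numbers and $\mu(V_a\otimes U_b)\subset T_{\ge a+b}$. Let $\mu_0$ be the degree-preserving part of $\mu$. Then $\delta(\mu)\le\delta(\mu_0)$.

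(b) $\delta$ is unchanged if $V$ is divided by a subspace that acts as zero. It is additive over a decomposition $U=\bigoplus U_i$ for which the spaces $\mu(V\otimes U_i)$ are independent.

(c) $\delta$ does not decrease if we enlarge $U$, compose $\mu$ with a linear map, or replace $V$ by a subspace $V'$.

*Proof.* For (a), the lowest-degree term of an element of $Z(\mu)$ lies in $Z(\mu_0)$. Part (b) and the first two claims of (c) are immediate. For the last claim, give $V',U,T$ degree $0$, give a complement of $V'$ degree $-1$, and apply (a) and (b). ∎

A *test* for $\mu$ is a pair $(\xi,\lambda)\in V^*\times U^*$ such that $\xi\otimes\lambda$ factors through $\mu$.

**Lemma 2.2.** Let $(\xi_j,\lambda_j)$, $1\le j\le M$, be tests with the $\xi_j$ linearly independent. Put $V'=\bigcap_j\ker\xi_j$ and $U_I=\bigcap_{j\in I}\ker\lambda_j$. For a random subset $I\subset\{1,\dots,M\}$,
$$\delta(\mu)\le\mathbb E\,\delta(\mu|_{V'\otimes U_I})\le\mathbb E\dim U_I .$$

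*Proof.* Adjoin the functionals $\xi_j\otimes\lambda_j$ to $\mu$, so that the target becomes $T\oplus\Bbbk^M$. This does not change $Z(\mu)$. Choose $v_1,\dots,v_M$ dual to the $\xi_j$. Give these vectors and $\Bbbk^M$ degree $-1$, and give $V',U,T$ degree $0$.

An element $\sum_Iv_I\wedge g_I$, with $g_I\in\Lambda V'\otimes U$, lies in $Z(\mu_0)$ exactly when each $g_I$ lies in $Z(\mu|_{V'\otimes U_I})$. Apply Lemma 2.1(a). ∎

Now let $R$ be a finitely generated domain over $\Bbbk$, and let $V_1,\dots,V_\kappa,U\subset R$ be finite dimensional. Write $Z(V_1,\dots,V_\kappa;U)$ and $\delta(V_1,\dots,V_\kappa;U)$ for the invariants of the pairing
$$(V_1\oplus\dots\oplus V_\kappa)\otimes U\to R^\kappa,\qquad(v_i)\otimes u\mapsto(v_iu).$$
Multiplying any one of these spaces by a nonzero rational function does not change $\delta$. So the notation also makes sense for spaces of sections of line bundles on a variety.

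**Corollary 2.3.** If $M=\sum\dim V_i\ge2\dim U+\gamma$ with $\gamma>0$, then
$$\delta(V_1,\dots,V_\kappa;U)\le\dim U\cdot\exp(-\gamma^2/2M).$$

*Proof.* Take $M$ general points and assign $\dim V_i$ of them to $V_i$. Evaluation at these points gives tests with independent $\xi_j$, and $\dim U_I=(\dim U-|I|)_+$. Apply Lemma 2.2 and Hoeffding's inequality. ∎

### Cutting along a divisor

Fix a prime element $F\in R$. For a subspace $W\subset R$, let $\overline W$ be its image in $R/(F)$, and let $W{:}F=\{f\in R:Ff\in W\}$. Thus $\dim W=\dim\overline W+\dim(W{:}F)$. If $W'\subset W$ has codimension at most $\eta$, then so do $\overline{W'}\subset\overline W$ and $W'{:}F\subset W{:}F$.

**Lemma 2.4.** Let $J_1,\dots,J_\kappa$ be ideals containing $F$, and put $V_i'=V_i\cap J_i$. Then
$$\delta(V_1,\dots,V_\kappa;U)\le\delta(V_1',\dots,V_\kappa';U{:}F)+\delta(\bar\mu).$$
Here $\bar\mu$ is the pairing of $\bigoplus_i(V_i/V_i'\oplus V_i')$ with $\overline U$ whose components are the multiplications
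$$V_i/V_i'\otimes\overline U\to R/J_i,\qquad V_i'\otimes\overline U\to J_i/FJ_i .$$

*Proof.* Grade the three spaces as follows.

- Give $\bigoplus V_i'$ degree $2$ and a complement in $\bigoplus V_i$ degree $0$.
- Give $U'=U\cap(F)$ degree $1$ and a complement $U_0$ degree $0$.
- Split the flag $R^\kappa\supset\bigoplus J_i\supset\bigoplus FJ_i$, and give the successive pieces degrees $0,2,3$.

The hypothesis of Lemma 2.1(a) holds. On $U_0$ the pairing $\mu_0$ is $\bar\mu$, with values in degrees $0$ and $2$. On $U'$ it is multiplication by $\bigoplus V_i'$, with values in degree $3$. Apply Lemma 2.1(b). ∎

Taking every $J_i=R$ gives the *plain cut*
$$\delta(V_1,\dots,V_\kappa;U)\le\delta(V_1,\dots,V_\kappa;U{:}F)+\delta(\overline V_1,\dots,\overline V_\kappa;\overline U).\tag{1}$$
Changing $J_1$ to $(F)$ gives the cut that *doubles* $V_1$:
$$\delta(V_1,V_2,\dots;U)\le\delta(V_1{:}F,V_2,\dots;U{:}F)+\delta(\overline V_1,\overline{V_1{:}F},\overline V_2,\dots;\overline U).\tag{2}$$
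For subspaces $V^{(u)},U^{(u)}\subset R$, repeated use of (2) in $R[t]$ with $F=t$ gives
$$\delta\Big(\bigoplus_{u=0}^{s}t^uV^{(u)};\ \bigoplus_{u=0}^{s-1}t^uU^{(u)}\Big)\le\sum_{u=0}^{s-1}\delta\big(V^{(u)},V^{(u+1)};U^{(u)}\big).\tag{3}$$

**Lemma 2.5.** Let $V_1,V_2\subset U$ have codimension at most $\eta$, and put $N=\dim U$. Suppose $\overline U$ and $\overline{U{:}F}$ both have dimension at least $\gamma+3\eta$, where $\gamma>0$. Then $\delta(V_1,V_2;U)\le N\exp(-\gamma^2/4N)$.

*Proof.* Apply (2). The hypotheses give
$$\dim(V_1{:}F)+\dim V_2\ge2\dim(U{:}F)+\gamma,$$
$$\dim\overline V_1+\dim\overline{V_1{:}F}+\dim\overline V_2\ge2\dim\overline U+\gamma .$$
Both left sides are at most $2N$. Apply Corollary 2.3 to both terms of (2). ∎

### Boundaries and individual degrees

View $g\in\Lambda V\otimes U$ as a $\Lambda V$-valued function on $\operatorname{Spec}R$. Write $\iota_x$ for contraction with evaluation at the point $x$. Then $g\in Z(V;U)$ means that $\iota_xg(x)=0$ for all $x$.

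When $U=V$, the *boundaries* are the cycles $g(x)=\iota_xh$ with $h\in\Lambda V$. They form a space of dimension $2^{\dim V}-1$. For $V=H^0(L)$, the quotient of $Z(V;V)$ by the boundaries is $\bigoplus_pK_{p,1}(X;L)$.

**Lemma 2.6.** For $g\in Z(V;V)$ define $\psi_g\in\Lambda V\otimes V\otimes V$ by
$$\psi_g(x,y)=\iota_xg(y)+\iota_yg(x).$$
Then $\psi_g=0$ if and only if $g$ is a boundary. We have $\psi_g(x,x)=0$ and $\iota_x\psi_g(x,y)=\iota_y\psi_g(x,y)=0$. The space $\Psi$ of all $\psi_g$ is stable under contractions.

*Proof.* Suppose $\psi_g=0$ and $g$ has exterior degree $p$. Choose points $x_i$ whose evaluations form a basis of $V^*$. The array $\iota_{x_{i_p}}\cdots\iota_{x_{i_1}}g(x_{i_0})$ is alternating in $i_1,\dots,i_p$. It vanishes when $i_0=i_1$, and it changes sign when $i_0$ and $i_1$ are exchanged. Hence it is alternating in all indices, so $g$ is a boundary. The other assertions follow because contractions anticommute and square to zero. ∎

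**Lemma 2.7.** Let $Y=\bigoplus Y_i\subset\Lambda V\otimes W$ be a graded subspace stable under contractions, with $W$ finite dimensional. Fix $a>0$ and let $N=\dim V\to\infty$.

(a) For $i\ge N/2-a\sqrt N$ we have $\dim Y_i\le C_a\binom Ni2^{-N}\dim Y$.

(b) Suppose $\dim Y\le2^N\exp(-\tau)$, where $\tau/\sqrt N\to\infty$. Then for large $N$ and $|i-N/2|\le a\sqrt N$ we have $\dim Y_i\le(1-\tau/4N)\dim Y_{i-1}$.

*Proof.* Order the basis vectors $v_I\otimes w_b$ first by $b$ and then by $\sum_{j\in I}2^j$. Since $Y$ is stable under contractions, the sets $I$ for which $v_I\otimes w_b$ is a leading term of $Y$ form a simplicial complex $\Sigma_b$. Thus $\dim Y_i=\sum_bf_i(\Sigma_b)$, where $f_i$ counts faces with $i$ elements.

(a) Double counting shows that $f_i/\binom Ni$ is nonincreasing in $i$. Hence $\dim Y\ge\dim Y_i\cdot\sum_{j\le i}\binom Nj/\binom Ni$. Now use the central limit theorem.

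(b) We may assume $Y\ne0$, so $\tau\le N\log2$. Fix $b$ with $f_i=f_i(\Sigma_b)>0$, and write $f_i=\binom xi$ with real $x\ge i$. If $x>N-\tau/4$, then
$$f_i\ge\binom Ni\Big(1-\frac{\tau}{4(N-i)}\Big)^i\ge2^N\exp\big(-(\tfrac12+o(1))\tau\big).$$
This contradicts the hypothesis, so $x\le N-\tau/4$. Lovász's form of the Kruskal–Katona theorem [Lo, Problem 13.31] says that $f_{i-1}\ge\binom x{i-1}$. Therefore $f_i/f_{i-1}\le(x-i+1)/i\le1-\tau/4N$ for large $N$. Sum over $b$. ∎

## 3. The projective plane

Let $S_e$ denote the space of polynomials of degree at most $e$ in $n$ variables.

**Proposition 3.1.** For $n=2$ we have $\delta(S_e;S_e)=O(e)$.

*Proof.* Let $e$ be large. Put $m=\lfloor e/4\rfloor$ and $g=(m-1)(m-2)/2$, so that $8g\le em$. A general plane projection of the rational normal curve of degree $m$ is an irreducible curve $C$ with $g$ nodes and no other singularities [Ha, IV.3]. The cut (2) along $C$ gives
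$$\delta(S_e;S_e)\le\delta(S_{e-m};S_{e-m})+\delta(V_1,V_2;V_1),$$
where $V_1=H^0(\mathcal O_C(e))$ and $V_2=H^0(\mathcal O_C(e-m))$. We show that the last term is at most $e$. The proposition then follows by summing a geometric series.

*Step 1: sections on the nodal curve.* Choose a coordinate $x$ on the normalization $\mathbb P^1$ such that the $i$-th node has finite preimages $\alpha_i,\beta_i$. For $t\ge2g$ and $\lambda\in\Bbbk^g$ put
$$\mathcal P(t,\lambda)=\{f\in\Bbbk[x]_{\le t}:f(\alpha_i)=\lambda_if(\beta_i)\text{ for all }i\}.$$
This space has dimension $t+1-g$ for every $\lambda$. We may identify $V_1=\mathcal P(em,\lambda)$ and $V_2=\mathcal P((e-m)m,\nu)$ for some $\lambda,\nu\in(\Bbbk^*)^g$.

Let $W=\mathcal P(t,\lambda')$ with $\lambda'\in(\Bbbk^*)^g$. The space $W+xW$ contains every polynomial of degree at most $t+1$ that vanishes at all the $\alpha_i$ and $\beta_i$. It also realizes all values at these points, because $\alpha_i\ne\beta_i$. So $W+xW=\Bbbk[x]_{\le t+1}$.

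It follows that $W\otimes\mathcal O_{\mathbb P^1}\to\mathcal O(t)$ is surjective, and its kernel $\mathcal M$ has $H^0(\mathcal M)=H^1(\mathcal M(1))=0$. Hence $\mathcal M$ is a sum of copies of $\mathcal O(-1)$ and $\mathcal O(-2)$, with multiplicities determined by $t$ and $g$.

Apply this to $W=\mathcal P(em-6g,\lambda')$ and to $V_2$. Write the sum of the two kernels as $\bigoplus_j\mathcal O(-a_j)$, where
$$a_j\in\{1,2\},\qquad\sum a_j=2em-m^2-6g.$$
Then $Z(W,V_2;\Bbbk[x]_{\le t})=H^0\big(\Lambda(\bigoplus_j\mathcal O(-a_j))\otimes\mathcal O(t)\big)$. So for a random set $J$ of indices,
$$\delta(W,V_2;\Bbbk[x]_{\le t})=\tfrac14\,\mathbb E\Big(t+1-\sum_{j\in J}a_j\Big)_+ .\tag{4}$$

*Step 2: making the gluing general.* Apply Lemma 2.2 to $\delta(V_1,V_2;V_1)$, using evaluation of the summand $V_1$ at $6g$ general points $y_j$. After dividing by the factors $x-y_j$ we obtain
$$\delta(V_1,V_2;V_1)\le\mathbb E\,\delta\big(\mathcal P(em-6g,\lambda'),V_2;\mathcal P(em-|I|,\lambda^I)\big).\tag{5}$$
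Here $\lambda^I_i=\lambda_i\prod_{j\in I}\frac{\beta_i-y_j}{\alpha_i-y_j}$ and $\lambda'=\lambda^{\{1,\dots,6g\}}$.

The sets $I$ with $|I|<g$ or $|I|>5g$ contribute $o(1)$ to (5), by Hoeffding's inequality.

For every other $I$, the map $y\mapsto(\lambda',\lambda^I)$ is dominant. Indeed, $\lambda^I/\lambda$ and $\lambda'/\lambda^I$ depend on disjoint sets of at least $g$ variables each. Their logarithmic Jacobians have entries
$$\frac1{y_j-\beta_i}-\frac1{y_j-\alpha_i}.$$
These are the values of $g$ linearly independent rational functions at general points, so both Jacobians have rank $g$.

The term of (5) indexed by such an $I$ therefore takes its generic value as a function of the two gluing vectors. By upper semicontinuity, it is at most the value obtained by replacing $\lambda^I$ with $0$. Moreover $\mathcal P(t,0)=\prod_i(x-\alpha_i)\cdot\Bbbk[x]_{\le t-g}$.

*Step 3: the estimate.* By (4) and (5), $\delta(V_1,V_2;V_1)\le\mathbb EY_++o(1)$, where
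$$Y=em-|I|-g+1-\sum_{j\in J}a_j$$
and $I,J$ are independent. We compute
$$\mathbb EY=\frac{m^2}2-g+1=\frac{3m}2,\qquad\operatorname{Var}Y=\frac{6g+\sum a_j^2}4\le em .$$
Hence $\mathbb EY_+\le3m/2+\sqrt{em}\le7e/8$. ∎

## 4. The cube

In Sections 4 and 5 we assume $n\ge3$. A function of a large parameter $b$ is *negligible* if it is $O(\exp(-cb^{n-1}))$ for some $c>0$. A polynomial multiple of a negligible function is negligible.

Write $[a_1,\dots,a_m]$ for the space of polynomials in $m$ variables of degree at most $a_i$ in the $i$-th variable.

The next lemma handles cuts in which Corollary 2.3 only just fails.

**Lemma 4.1.** Let $R=\Bbbk[x,y]$ and $F=y-x^h$. Consider a cut (1) or (2) in which $V_\kappa$ is not doubled. Let $M$ be the total dimension of the spaces before the semicolon in its last term. Let $\gamma$ be an integer with
$$0\le\gamma\le\min(\dim\overline V_\kappa,\ \dim\overline{V_\kappa{:}F}),\qquad\theta:=M/2+\gamma/4-\dim\overline U>0 .$$
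Then the inequality of the cut holds after two changes: in the first term on the right, $V_\kappa$ is replaced by a suitable subspace of codimension $\gamma$; and the last term is replaced by $\dim\overline U\cdot\exp(-2\theta^2/M)$.

*Proof.* Choose $M$ general points on the curve $F=0$, and assign them to the spaces as in Corollary 2.3. Let $\Gamma$ consist of $\gamma$ of the points assigned to $\overline V_\kappa$. Apply Lemma 2.4 with $J_\kappa$ the ideal of $\Gamma$ and the other $J_i$ as before. Then $V'_\kappa$ has codimension $\gamma$.

Each of the $M$ points still gives a test for $\bar\mu$. The points of $\Gamma$ give functionals on $V_\kappa/V_\kappa'$. The other points assigned to $\overline V_\kappa$ give functionals on $V'_\kappa$.

Each $z\in\Gamma$ also gives a second test. The functional $f\mapsto\partial_yf(z)$ vanishes on $FJ_\kappa$, and
$$\partial_y(vu)(z)=\partial_yv(z)\,u(z)\qquad(v\in V_\kappa',\ u\in U).$$
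On the subspace $F\cdot(V_\kappa{:}F)\subset V_\kappa'$ all evaluations on the curve vanish. On the same subspace the new functionals are $Fw\mapsto w(z)$, and these are independent. So the $M+\gamma$ tests have independent first components.

In Lemma 2.2, the space $\overline U_I$ is cut out by vanishing at a random set of the $M$ points. The points occur independently, with probability $3/4$ in $\Gamma$ and $1/2$ elsewhere. Their expected number is $M/2+\gamma/4$, and $\overline U_I=0$ once at least $\dim\overline U$ of them occur. Apply Hoeffding's inequality. ∎

**Lemma 4.2.** In $n-1$ variables let $W=[b,\dots,b]$ and $U_\rho=[2b,\dots,2b,\rho b]$. Then $\delta(W,W;U_1)$ and $\delta(W,W,W;U_2)$ are negligible.

*Proof.* We treat $\rho=1$ and $\rho=2$ together. There are $\rho+1$ copies of $W$.

*Reduction to two variables.* Suppose $W=[b,\dots,b,\ell]$ and $U=[2b,\dots,2b,\ell']$ in $m\ge3$ variables. Take $F=z_m-z_{m-1}^{b+1}$. Then $U{:}F\subset U$, and no nonzero element of $U$ is divisible by $F^2$. In $m-1$ variables,
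$$\overline W=[b,\dots,b,\ b+(b+1)\ell],\qquad\overline U\subset[2b,\dots,2b,\ 2b+(b+1)\ell'].$$
Two plain cuts therefore remove one variable at the cost of a factor $2$. Repeating this, we may assume that
$$W=[b,\ell],\qquad U=[2b,\ell'],\qquad\ell\sim b^{n-2},\qquad\ell'\sim\rho\ell .$$

*Nine cuts.* Put $h=\lfloor b/5\rfloor$, $F=y-x^h$ and $\sigma=h\ell\asymp b^{n-1}$. For $a\ge h$ and $s\ge1$ we have
$$[a,s]{:}F=[a-h,s-1],\qquad\dim\overline{[a,s]}=a+hs+1 .\tag{6}$$
Apply Lemma 4.1 nine times in succession, with $\gamma_j=\lfloor100^{\,j-10}\sigma\rfloor$ at step $j$. If $\rho=1$, double nothing. If $\rho=2$, double one space at each step, using each of the three spaces three times. At each step, any space that is not being doubled plays the role of $V_\kappa$.

Before step $j$, each $V_i$ lies in a box $[a,s]$ with $2h\le a\le b$ and $\ell-3\le s\le\ell$. Its codimension in that box is at most
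$$\eta_j=\sum_{i<j}\gamma_i\le100^{\,j-10}\sigma/99 .$$
By (6), both $\overline V_i$ and $\overline{V_i{:}F}$ have dimension between $\sigma-\eta_j-o(\sigma)$ and $\sigma+o(\sigma)$. Also $\dim\overline U=\rho\sigma+o(\sigma)$.

Exactly $2\rho$ spaces contribute to $M$. So $\gamma_j$ is admissible, and for large $b$
$$\theta\ge\gamma_j/4-\rho\eta_j-o(\sigma)\ge100^{\,j-10}\sigma/5 .$$
Since $M=O(\sigma)$, all nine error terms are negligible.

After the ninth step, $U$ has become $[2b-9h,\ell'-9]$, of dimension $(\rho+o(1))\sigma$. Each of the $\rho+1$ spaces $V_i$ has dimension at least $(2-\frac1{99}-o(1))\sigma$. By Corollary 2.3 the remaining term is negligible. ∎

**Proposition 4.3.** For $V=[b,\dots,b]$ in $n$ variables, $\delta(V;V)\le1+\text{negligible}$.

*Proof.* Put $N=\dim V$. By Lemma 2.6 it suffices to show that $2^{-N}\dim\Psi$ is negligible. Let
$$Y_j=\{(x,y)\in\mathbb A^n\times\mathbb A^n:y_i=x_i\text{ for }i>j\},$$
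and let $\Psi_j\subset\Psi$ consist of the elements that vanish on $Y_j$. Then $\Psi_0=\Psi$ and $\Psi_n=0$. We bound each quotient $\Psi_{j-1}/\Psi_j$ by restricting to $Y_j$.

*The case $j\ge2$.* For $\psi\in\Psi_{j-1}$, the restriction $\psi|_{Y_j}$ is divisible by $x_j-y_j$. Expand the quotient in monomials in $y_1,\dots,y_j$. There are at most $N$ coefficients. Since $\iota_x\psi=0$, each coefficient lies in $Z(V;Q_j)$, where
$$Q_j=[b,\dots,b,\ b-1,\ 2b,\dots,2b]$$
has $b-1$ in position $j$.

Apply (3) with $t=x_j$, and list $x_1$ last among the remaining variables. This gives $\delta(V;Q_j)\le b\,\delta(W,W;U_1)$, which is negligible.

*The case $j=1$.* On $Y_1$ write $x=(s,z)$ and $y=(t,z)$. The function $\iota_{(s,z)}g(t,z)$ vanishes when $s=t$, so it equals $(s-t)G(s,t,z)$ for a polynomial $G$. Therefore
$$\psi_g|_{Y_1}=(s-t)\big(G(s,t,z)-G(t,s,z)\big)=(s-t)^2\chi .$$
Here $\chi$ has degree at most $b-2$ in each of $s$ and $t$, and at most $2b$ in each $z_i$.

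Filter by the order of $\chi$ in $t$. The lowest coefficient of $\chi$ is killed by both $\iota_{(s,z)}$ and $\iota_{(0,z)}$. Hence $2^{-N}\dim(\Psi_0/\Psi_1)\le b\,\delta(\mu)$, where
$$\mu:\ \bigoplus_{u=0}^bs^uW\ \otimes\ \bigoplus_{v=0}^{b-2}s^vU_2\to\Bbbk[s,z]^2,\qquad f\otimes f'\mapsto(ff',\ f|_{s=0}\cdot f').$$

Give $s^uW$ degree $-u^2$, and give $s^vU_2$ degree $-(v+\frac32)^2$. In the second component of the target, give $s^v\Bbbk[z]$ degree $-(v+\frac32)^2$. In the first component, keep only the pieces $s^w\Bbbk[z]$ with $1\le w\le2b-2$. Give such a piece the largest degree of a pair $(u,v)$ with $u+v=w$.

That maximum is attained only at the pair with $u\in\{v+1,v+2\}$. So $\mu_0$ is a direct sum over $v$, and in the summand indexed by $v$ the three spaces $W$, $s^{v+1}W$, $s^{v+2}W$ multiply into separate targets. Thus $\delta(\mu)\le b\,\delta(W,W,W;U_2)$, which is negligible. ∎

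## 5. The simplex

Inside $\delta(\,\cdot\,;\,\cdot\,)$, a bounded subset of $\mathbb R^n$ stands for the span of the Laurent monomials with exponents in that subset.

**Lemma 5.1.** Let $\Pi$ be a polytope, let $Q\subset\Pi$, and let $\ell_1,\dots,\ell_s$ be affine functions. Put $\Pi_i=\{x\in\Pi:\ell_i(x)=\max_j\ell_j(x)\}$ and $Q_i=(Q\cap\Pi_i)\setminus\bigcup_{j<i}\Pi_j$. Then
$$\delta(\Pi;Q)\le\sum_i\delta(\Pi_i;Q_i).$$

*Proof.* Put $\beta=\max_i\ell_i$ and $\alpha=\max_i(\ell_i-i\epsilon)$. For small $\epsilon>0$, a lattice point $v\in Q$ satisfies $\alpha(v)=\ell_i(v)-i\epsilon$ exactly when $v\in Q_i$.

Suppose $u+v=u'+v'$ for lattice points $(u,v)\in\Pi_i\times Q_i$ and $(u',v')\in\Pi\times Q$. Then
$$\beta(u')+\alpha(v')\ge\ell_i(u')+\ell_i(v')-i\epsilon=\beta(u)+\alpha(v).$$
Equality holds exactly when $(u',v')\in\Pi_i\times Q_i$.

Grade the two factors by $-\beta$ and $-\alpha$. In the target keep only the monomials $x^{u+v}$ with $(u,v)$ in some $\Pi_i\times Q_i$, and give them degree $-\beta(u)-\alpha(v)$. Then $\mu_0$ is the direct sum of the pairings for $(\Pi_i;Q_i)$, and Lemma 2.1 applies. ∎

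**Proposition 5.2.** Let $\Pi$ be an $n$-dimensional rational polytope with a facet $G$. Then $\delta(e\Pi;e\Pi\setminus eG)$ is negligible as $e$ runs over the multiples of a suitable positive integer.

*Proof.* *Case 1: $\Pi$ has another facet parallel to $G$.* Choose lattice coordinates in which the two facets of $e\Pi$ lie at heights $0$ and $s=O(e)$, with $eG$ at height $s$. Let $A_u\subset\mathbb Z^{n-1}$ be the layer of lattice points at height $u$. By (3) and Lemma 2.1(c),
$$\delta(e\Pi;e\Pi\setminus eG)\le\sum_{u<s}\delta(A_u,\ A_u\cap A_{u+1};\ A_u).$$

A point of $A_u\setminus A_{u+1}$ lies within bounded distance of a nonhorizontal facet hyperplane. Hence $|A_u\setminus A_{u+1}|=O(e^{n-2})$. Each slice of $e\Pi$ contains a convex combination of the two parallel facets. Hence $A_u$ contains a translate of $\{0,\dots,2h\}^{n-1}$ with $h\asymp e$. Both estimates are uniform in $u$.

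Let $U$ be the span of $A_u$, and let $F=z_2-z_1^h$. Up to a monomial factor, both $U$ and $U{:}F$ contain $[h-1,\dots,h-1]$, and this space injects modulo $F$. So Lemma 2.5 applies with $\eta=O(e^{n-2})$ and $\gamma\asymp\dim U\asymp e^{n-1}$. Every term of the sum is therefore negligible, uniformly in $u$.

*Case 2: $\Pi$ is a simplex.* Use barycentric coordinates $a_0,\dots,a_n$ with $G=\{a_0=0\}$, and read indices modulo $n+1$. Put $b_j=a_j-\frac1{n+1}$ and $\ell_i=b_0+\dots+b_i$ for $0\le i\le n$.

The cell $\Pi_{i-1}$ on which $\ell_{i-1}$ is maximal is cut out by the inequalities $b_i+\dots+b_{i+j}\le0$ for all $j\ge0$. It lies in the slab $0\le a_i\le\frac1{n+1}$. In the coordinates $a_i,\dots,a_{i+n-1}$ it contains the cube $[0,\frac1{n+1}]^n$. So it has parallel facets on $a_i=0$ and $a_i=\frac1{n+1}$. The second of these facets lies in $\Pi_i$.

Order the cells as $\Pi_n,\Pi_{n-1},\dots,\Pi_0$, and apply Lemma 5.1 to their dilates. The first cell loses its facet $a_0=0$, which lies in $G$. Each later cell $\Pi_{i-1}$ loses its facet $a_i=\frac1{n+1}$. Case 1 applies to every cell.

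*Case 3: general $\Pi$.* Choose a regular triangulation with rational vertices. Its dual graph is connected. So we can order the simplices so that the first has a facet in $G$ and each later one shares a facet with an earlier one. Apply Lemma 5.1 and Case 2. ∎

**Proposition 5.3.** As $e$ runs over the multiples of a suitable $e_0$, the density $\delta(S_e;S_{e-1})$ is negligible, and $\delta(S_e;S_e)\le1+\text{negligible}$.

*Proof.* Let $\Delta=\{x_i\ge0,\ \sum x_i\le1\}$. The first claim is Proposition 5.2 for the facet $\sum x_i=1$.

For the second claim, subdivide $\Delta$ using the functions $0,\ x_1-\frac1n,\dots,x_n-\frac1n$, in that order. The first cell is the cube $[0,\frac1n]^n$, and every other cell shares a facet with it. Apply Lemma 5.1 to the dilates. Proposition 4.3 bounds the term of the cube, and Proposition 5.2 bounds the other terms. ∎

## 6. Arbitrary varieties

Fix a line bundle $B$ on $X$. Choose a very ample multiple $H$ of $A$ such that $H^j(B-iH)=0$ for all $j<n$ and $i\ge1$. This is possible by Serre duality and Serre vanishing. Choose a finite map $\pi:X\to\mathbb P^n$ with $\pi^*\mathcal O(1)=H$.

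**Lemma 6.1.** We have $\pi_*B\cong\mathcal O^{h^0(B)}\oplus\mathcal G$, where $\mathcal G$ is a subsheaf of $\mathcal O(-1)^{\rho}$ for some $\rho$.

*Proof.* The sheaf $\mathcal F=\pi_*B$ is locally free. By Serre duality, $H^i(\mathcal F^\vee(-i))=H^{n-i}(\mathcal F(i-n-1))^*=0$ for $1\le i\le n$. So $\mathcal F^\vee$ is $0$-regular, hence globally generated, and $\mathcal F$ embeds in a trivial bundle.

The composite of $H^0(\mathcal F)\otimes\mathcal O\to\mathcal F$ with this embedding is an injective constant matrix, so it splits. Thus $\mathcal F=\mathcal O^{h^0(B)}\oplus\mathcal G$ with $H^0(\mathcal G)=0$.

Now $H^i(\mathcal G^\vee(-1-i))=H^{n-i}(\mathcal G(i-n))^*=0$ for $1\le i\le n$. So $\mathcal G^\vee(-1)$ is globally generated, which gives the embedding of $\mathcal G$. ∎

**Proposition 6.2.** Put $\delta_B=\delta(H^0(L);H^0(B+L))$. If $n=2$, then $\delta_B=O(d)$. If $n\ge3$, then $\delta_B\le h^0(B)+\exp(-cd^{n-1})$ for some $c>0$ and all $d\gg0$.

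*Proof.* Write $L=eH+D$, where $e\asymp d$ is a multiple of $e_0$ (take $e_0=1$ if $n=2$) and $D$ belongs to a fixed finite list of smooth irreducible very ample divisors. Work on an affine open set that meets $D$ and trivializes the line bundles involved. The cut (2) along $D$ gives
$$\delta_B\le\delta\big(H^0(eH);H^0(B+eH)\big)+\delta\big(H^0(L)|_D,\ H^0(L-D)|_D;\ H^0(B+L)|_D\big).$$

In the first term, restrict the exterior variables to $\pi^*S_e\subset H^0(eH)$. By Lemmas 2.1 and 6.1, that term is at most
$$h^0(B)\,\delta(S_e;S_e)+\rho\,\delta(S_e;S_{e-1}).$$
Propositions 3.1 and 5.3 bound this as required.

If $n=2$, the second term is at most $\dim H^0(B+L)|_D=O(d)$.

Suppose $n\ge3$, and fix a sufficiently ample $B'$. Multiplication by suitable sections embeds all three spaces of the second term in $U=H^0(D,L+B')$, each with codimension $O(d^{n-2})$. Since $\dim D\ge2$, Bertini's theorem gives an integral divisor on $D$ in the class $\lfloor e/3\rfloor H$. Let $F$ be a local equation for it. By asymptotic Riemann–Roch, $U$, $\overline U$ and $\overline{U{:}F}$ all have dimension $\asymp d^{n-1}$. By Lemmas 2.1(c) and 2.5, the second term is negligible. ∎

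## 7. Proofs of the theorems

Put $V=H^0(L)$, $N=r+1$ and $\mathcal M=\ker(V\otimes\mathcal O_X\to L)$. Write $p(a)=\lfloor r/2+a\sqrt r/2\rfloor$. If the conjecture holds for row $q$, then $k_{p(0),q}\ne0$ for $d\gg0$, and
$$k_{p(a),q}/k_{p(0),q}\to e^{-a^2/2}\quad\text{for every }a.\tag{7}$$

We first record two standard computations.

**Duality.** For $d\gg0$ we have $H^i(mL)=0$ for all $i,m\ge1$. The sequences
$$0\to\Lambda^{j+1}\mathcal M\to\Lambda^{j+1}V\otimes\mathcal O_X\to\Lambda^j\mathcal M\otimes L\to0$$
and Serre duality then give, for $q\ge2$,
$$K_{p,q}\cong H^{q-1}(\Lambda^{p+q-1}\mathcal M\otimes L)\cong H^{n-q+1}(\Lambda^{r-p-q+1}\mathcal M\otimes\omega_X)^* .$$
So the rows $q>n+1$ vanish. Green's vanishing theorem [G, Theorem 3.a.1] says that $H^0(\Lambda^j\mathcal M\otimes\omega_X)=0$ for $j\ge h^0(\omega_X)$. So row $n+1$ vanishes unless $p=r-O(1)$. Row $0$ vanishes for $p>0$.

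Put $Z'=Z(V;H^0(\omega_X+L))$, so that $Z'_j=H^0(\Lambda^j\mathcal M\otimes\omega_X\otimes L)$. Twisting the sequence above by $\omega_X$ gives
$$k_{p,n}\le\dim Z'_{r-n-p}+h^1(\omega_X)\binom N{r-n-p+1}.\tag{8}$$
If $h^0(\omega_X)=h^1(\omega_X)=0$, then $k_{p,n}=\dim Z'_{r-n-p}$.

**Euler characteristic.** Write $\sum_mh^0(mL)z^m=(1-z)^{-n-1}\sum_{i=0}^{n+1}h_iz^i$. Computing the Hilbert series from the resolution gives
$$\sum_q(-1)^qk_{j-q,q}=\sum_i(-1)^ih_i\binom{r-n}{j-i}.\tag{9}$$
Here $h_0=1$ and $h_{n+1}=\pm(\chi(\mathcal O_X)-1)$. For fixed $m$ we have $h^0(mL)=m^nr+O(d^{n-1})$. Hence, up to errors $O(d^{n-1})$, we have $(h_1,h_2)=(r,r)$ when $n=2$, and $(h_1,h_2,h_3)=(r,4r,r)$ when $n=3$.

### Proof of Theorem A

Here $d\asymp\sqrt r$. In the stated range of $p$, changing either argument of a binomial coefficient by a bounded amount changes its value by a bounded factor. Taking $j=p+1$ in (9) gives
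$$k_{p,1}-k_{p-1,2}=r\left[\binom{r-2}p-\binom{r-2}{p-1}\right]+O(d)\binom{r-1}p=\binom{r-1}p\big(r-2p+O(\sqrt r)\big).\tag{10}$$

For $p\ge r/2$, apply Lemma 2.7(a) to $Z(V;V)$ and use Proposition 6.2 with $B=\mathcal O_X$. This gives $k_{p,1}=O(d)\binom{r-1}p$.

For $p\le r/2$, apply Lemma 2.7(a) to $Z'$ and use Proposition 6.2 with $B=\omega_X$. Together with (8), this gives $k_{p-1,2}=O(d)\binom{r-1}p$.

In each case (10) determines the other entry. This proves both formulas.

Let $C$ be a constant valid for the error terms when $\varepsilon=1/4$, and suppose the conjecture holds for $q=1$. For $a>0$ the first formula gives
$$\liminf_{d\to\infty}\frac{k_{p(-a),1}}{k_{p(0),1}}\ge e^{-a^2/2}\,\frac{a-C}{C}.$$
This contradicts (7) when $a>2C$. For $q=2$, use the second formula and $p(a)$ in the same way. ∎

### Proof of Theorem B

We have $\sum_pk_{p,1}=\dim Z(V;V)-(2^N-1)$. So the upper bound follows from Proposition 6.2 with $B=\mathcal O_X$.

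For the lower bound we use the classical syzygies attached to a pencil. Take independent sections $s_0,s_1\in H^0(H)$. Put $\phi=s_1/s_0$ and $W=s_0H^0(L-H)\subset V$, so that $\dim W=r-O(d^{n-1})$. For $0\ne w\in\Lambda^{p+1}W$ with $p\ge1$, the function $g(x)=\phi(x)\,\iota_xw$ lies in $Z(V;V)$, and
$$\psi_g(x,y)=(\phi(y)-\phi(x))\,\iota_x\iota_yw\ne0 .$$
By Lemma 2.6, $k_{p,1}\ge\binom{\dim W}{p+1}$. Summing over $p$ gives the lower bound.

Next apply Lemma 2.7(b) to $Y=\Psi$. Here $\dim Y_i=k_{i+1,1}$, and the upper bound lets us take $\tau\asymp d^{n-1}$. Since $n\ge3$, we have $\tau/\sqrt N\to\infty$. Also $\tau/N\asymp1/d$. This proves $k_{p+1,1}\le(1-c/d)k_{p,1}$ in the stated range, after decreasing $c$ if necessary. Consequently
$$k_{p(1),1}\le(1-c/d)^{\sqrt r/2-1}\,k_{p(0),1}.$$
The factor on the right tends to $0$, because $\sqrt r/d\to\infty$. This contradicts (7).

Finally, suppose $H^{n-1}(\mathcal O_X)=H^n(\mathcal O_X)=0$. Then $k_{p,n}=\dim Z'_{r-n-p}$, and Proposition 6.2 gives $\dim Z'\le2^N\exp(-cd^{n-1})$. Lemma 2.7(b), applied to $Z'$, gives $k_{p(-1),n}\le o(1)\cdot k_{p(0),n}$. This again contradicts (7). ∎

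### Proof of Theorem C

By Proposition 6.2, both $Z(V;V)$ and $Z'$ have dimension $O(2^N)$. By Lemma 2.7(a) and (8), both $k_{p+1,1}$ and $k_{p-1,3}$ are $O\big(\binom rp\big)$ for $|p-r/2|\le a\sqrt r$. Taking $j=p+2$ in (9) gives
$$k_{p,2}=r\left[4\binom{r-3}p-\binom{r-3}{p+1}-\binom{r-3}{p-1}\right]+O(d^2)\binom rp .$$
Each binomial coefficient in the bracket equals $\frac18\binom rp(1+O(r^{-1/2}))$. Hence $k_{p,2}=\frac r4\binom rp(1+O(1/d))$. By Stirling's formula, the conjectured limit holds with $F_2(d)=2^{1-r}\sqrt{2\pi/r}$. ∎
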